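\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\vol}{\operatorname{vol}}

\title{On the scissors congruence class of a generic polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Because of the Regge symmetries, a generic Euclidean or hyperbolic tetrahedron is scissors congruent to eleven other tetrahedra. We prove that nothing of the kind happens in higher dimension: for $d\geq4$, a generic Euclidean, spherical or hyperbolic $d$-simplex is the only simplex in its scissors congruence class. More generally, except possibly in Euclidean $4$-space, a generic convex polytope is determined by its class among the convex polytopes with no more facets. In the curved geometries we also show that every algebraic transformation of polytopes which preserves the volume, and does not increase the number of facets, is trivial.
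\end{abstract}

\maketitle

Throughout, $X$ is one of the spaces $\mathbf E^d$, $\mathbf S^d$, $\mathbf H^d$. Polytopes are compact, convex and of dimension $d$, and spherical ones lie in an open hemisphere. A \emph{ridge} is a face of codimension $2$. Congruences may reverse the orientation.

\section{Introduction}

Take a tetrahedron in which two opposite edges have lengths $x,y$ and the four others have lengths $a_1,\dots,a_4$. Put $s=(a_1+\dots+a_4)/2$. The \emph{Regge symmetry}
\[
(\mathcal R)\qquad (x,y,a_1,a_2,a_3,a_4)\longmapsto(x,y,s-a_1,s-a_2,s-a_3,s-a_4)
\]
produces a second tetrahedron with the same volume, which in general is not congruent to the first. It was found by Ponzano and Regge \cite{PR} through the $6j$-symbols.

\subsection{The situation in dimension three}
The following is known about $(\mathcal R)$.
\begin{itemize}
\item[\bf 1.] {\bf [Volume].} It preserves the volume in all three geometries; see \cite{AI} for a geometric proof.
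\item[\bf 2.] {\bf [Dissections].} It preserves the scissors congruence class in $\mathbf E^3$ (Roberts \cite{Ro}) and in $\mathbf H^3$ (Mohanty \cite{Mo}). A generic tetrahedron thus belongs to a family of twelve mutually scissors congruent ones.
\item[\bf 3.] {\bf [Weyl group].} It belongs to a group of $23040$ symmetries isomorphic to $W(D_6)$ (Doyle and Leibon \cite{DL}). Rudenko \cite{Ru} explained this group by means of rational elliptic surfaces.
\end{itemize}

Do simplices of higher dimension have such hidden symmetries? To our knowledge this has not been decided for any $d\geq4$. We show that they do not, and that the reason is not specific to simplices.

\subsection{The situation in higher dimension}
Call a polytope \emph{generic} if it is simple and the Gram matrix of its unit facet normals satisfies no algebraic relation over $\Q$ besides those forced by its rank and its diagonal (see \S\ref{S:gram}). Almost every simple polytope is generic. For a spherical or hyperbolic simplex, the condition says that the cosines of the dihedral angles are algebraically independent.

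\begin{thm}\label{T:simplex}
Let $d\geq4$. In $\mathbf E^d$, $\mathbf S^d$ or $\mathbf H^d$, a simplex which is scissors congruent to a generic simplex is congruent to it.
\end{thm}

\begin{thm}\label{T:polytope}
Let $X$ be $\mathbf S^d$ or $\mathbf H^d$ with $d\geq4$, or $\mathbf E^d$ with $d\geq5$. Let $P\subset X$ be a generic polytope with $f$ facets. Every polytope with at most $f$ facets which is scissors congruent to $P$ is congruent to $P$.
\end{thm}

One can also regard $(\mathcal R)$ as a functional equation for the volume, with algebraic arguments. Such equations do not exist in higher dimension either. A \emph{Nash family} is a family of polytopes of constant combinatorial type, parametrized by an open ball $U\subset\R^m$, whose unit facet normals are real-analytic algebraic functions of the parameter. It is \emph{complete} if the map from $U$ to the space of tuples of hyperplanes is a submersion somewhere.

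\begin{thm}\label{T:volume}
Let $X$ be $\mathbf S^d$ or $\mathbf H^d$ with $d\geq4$. Let $(P_x)_{x\in U}$ be a complete Nash family of polytopes with $f$ facets, and $(Q_x)_{x\in U}$ a Nash family of polytopes with at most $f$ facets. If $\vol P_x-\vol Q_x$ is constant, then $Q_x$ is congruent to $P_x$ for every $x$.
\end{thm}

We add some comments on these statements and on related work.
\begin{itemize}
\item The second polytope is not assumed to be generic, simple, or combinatorially equivalent to the first.
\item The bound $d\geq 4$ is sharp, by $(\mathcal R)$. Some genericity is needed too: in every dimension, the Hill simplices form a continuous family of Euclidean simplices scissors congruent to cubes \cite{Ha}.
\item In $\mathbf E^4$ we treat only simplices. We do not know whether Theorem \ref{T:polytope} holds there.
\item The closest result we know of is due to Gkioulekas, Gortler, Theran and Zickler \cite{GGTZ}. They determine the linear automorphisms of the varieties of unsquared distances of Euclidean point configurations, and find that $(\mathcal R)$ is the only source of unexpected ones. The idea of converting a coincidence at a generic point into a correspondence between edges goes back to \cite{BK,GTT}. These works do not deal with scissors congruence.
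\end{itemize}

The main idea is to look at the second Dehn invariant. Every face of codimension $4$ contributes to it through its own quadratic extension of the field of dihedral angles. Galois theory separates these contributions. Each of them remembers the span of six dihedral angles, and the spans overlap enough to remember the angles one by one.

\subsection{Plan of the paper}
Section \ref{S:prelim} collects known material. Section \ref{S:angles} describes the algebraic properties of the angles of a generic polytope. Theorem \ref{T:polytope} is proved in Section \ref{S:main}, the remaining case of Theorem \ref{T:simplex} in Section \ref{S:E4}, and Theorem \ref{T:volume} in Section \ref{S:volume}. Section \ref{S:questions} contains two questions.

\section{Gram matrices, Dehn invariants and frameworks in brief}\label{S:prelim}

We fix a countable algebraically closed field $k\subset\C$. Except in Section \ref{S:volume}, one may take $k=\overline\Q$. The group
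\[
M=\C^*/k^*
\]
is a $\Q$-vector space. We use the same letter for a number and for its class in $M$.

Let $k\subset K\subset\C$ be a field and let $\delta\in K^*$ be a non-square. We write $M_\delta\subset M$ for the span of the elements of norm $1$ of $K(\sqrt\delta)$. \emph{The spaces $M_\delta$ attached to distinct square classes are in direct sum.} Indeed, the Galois group of a compositum of such quadratic extensions acts on them through distinct characters.

\subsection{Gram matrices}\label{S:gram}
Put $r=d$ if $X=\mathbf E^d$ and $r=d+1$ otherwise. The hypothesis on $X$ in Theorem \ref{T:polytope} is then $r\geq5$.

The outer unit normals $n_1,\dots,n_f$ of a polytope $P$ lie in a real quadratic space of dimension $r$. Their Gram matrix $G=(g_{jl})$ belongs to the variety $Y_{f,r}$ of symmetric matrices of rank at most $r$ with unit diagonal. This variety is the image of $\Sigma^f$, where $\Sigma$ is the complex unit sphere in $\C^r$. It is irreducible, of dimension $f(r-1)-\binom r2$. We say that $G$ is \emph{$k$-generic} if it is a generic point of $Y_{f,r}$ over $k$. Thus $P$ is generic when it is simple and $G$ is $\overline\Q$-generic.

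For $I\subset\{1,\dots,f\}$, let $D_I$ be the corresponding principal minor of $G$ and $F_I$ the intersection of the facets indexed by $I$. If $G$ is $k$-generic, any $r$ normals are independent. So a face of codimension $s<r$ is $F_I$ for a unique $I$, with $|I|=s$, and we identify it with $I$. In particular $P$ is automatically simple when $X$ is curved.

A ridge is a pair $e=\{j,l\}$. If $\theta_e$ is its dihedral angle, we put $z_e=\exp(i\theta_e)$ and $z_e^q=\exp(iq\theta_e)$ for $q\in\Q$. Then
\[
g_e=-\tfrac12\,(z_e+z_e^{-1}),\qquad D_e=\sin^2\theta_e .
\]
Let $I=e\cup\{a,b\}$ be a face of codimension $4$. Write $\theta_{I|e}$ for the dihedral angle of the polytope $F_e$ along $F_I$, and put $z_{I|e}=\exp(i\theta_{I|e})$. Projecting $n_a$ and $n_b$ orthogonally to the normals indexed by $e$ gives
\[
\cos\theta_{I|e}=\frac{-\mu}{\sqrt{D_{e\cup a}D_{e\cup b}}},\qquad
\sin^2\theta_{I|e}=\frac{D_eD_I}{D_{e\cup a}D_{e\cup b}},
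\]
where $\mu$ is the minor of $G$ with rows $(e,a)$ and columns $(e,b)$. Hence
\begin{equation}\label{E:norm}
z_{I|e}^2=\frac{\mu-i\sin\theta_e\sqrt{D_I}}{\mu+i\sin\theta_e\sqrt{D_I}} .
\end{equation}

\subsection{Dehn invariants}
Let $\mathcal P(X^d)$ be the scissors congruence group. The rule $[P]\mapsto\sum_F\theta_F\otimes[F]$, where $F$ runs over the ridges, defines a homomorphism
\[
\mathcal P(X^d)\longrightarrow(\R/\pi\mathbf Z)\otimes\mathcal P(X^{d-2});
\]
see \cite{Sa,Go}. The reason is that a cut along a hyperplane can only split a ridge, split an angle, or create two equal ridges with supplementary angles.

Apply this map once or twice, and then take volumes, a point having volume $1$. This gives two invariants of scissors congruence:
\begin{align*}
\mathcal D_1(P)&=\sum_F z_F\otimes\vol F&&\in M\otimes\R,\\
\mathcal D_2(P)&=\sum_{F\supset F'}z_F\otimes z_{F'|F}\otimes\vol F'&&\in M\otimes M\otimes\R .
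\end{align*}
Here $F'$ runs over the ridges of $F$, and tensor products are over $\Q$.

\subsection{Frameworks}
A graph is \emph{rigid} (resp.\ \emph{globally rigid}) in $\R^m$ if a generic placement of its vertices in $\R^m$ is determined locally (resp.\ uniquely), up to congruence, by the lengths of the edges. We use the following results.
\begin{itemize}
\item[(F1)] The graph of a simplicial $d$-polytope, $d\geq3$, is rigid in $\R^d$ \cite{W2}.
\item[(F2)] If moreover $d\geq4$ and the graph is $(d+1)$-connected, it is globally rigid in $\R^d$ \cite{CJT}.
\item[(F3)] A graph is rigid (resp.\ globally rigid) in $\R^m$ if and only if the cone over it is so in $\R^{m+1}$ \cite{W1,CW}.
\item[(F4)] A graph which remains rigid in $\R^m$ after deleting any one vertex is globally rigid in $\R^m$ \cite{Ta}.
\item[(F5)] If a graph is globally rigid in $\R^m$, then a generic placement in $\C^m$ has the same pairwise squared distances as every complex placement with the same squared edge lengths \cite{GT}.
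\end{itemize}

The facets and ridges of a simple polytope $P$ are the vertices and edges of a graph $\Gamma$, which is the graph of the dual simplicial polytope. By (F1), $\Gamma$ is rigid in $\R^d$. It is a spanning subgraph of the cone over $\Gamma-v$ for every vertex $v$, so (F3) and (F4) show that it is globally rigid in $\R^{d-1}$. In all three geometries, therefore, $\Gamma$ is rigid in $\R^{r-1}$.

\section{The angles of a generic polytope}\label{S:angles}

\subsection{The Gram determinant as a Laurent polynomial}
In this subsection the $z_e$ are indeterminates, indexed by the pairs in a set of $s\geq4$ elements. Put $R_\nu=k[z_e^{\pm1/\nu}]$ and $R=\bigcup_\nu R_\nu$. The units of these rings are the monomials. Let $D\in R_1$ be the determinant of the symmetric matrix with unit diagonal and entries $g_e=-(z_e+z_e^{-1})/2$.

\begin{lem}\label{L:irred}
The polynomial $D$ is irreducible in every $R_\nu$.
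\end{lem}

\begin{proof}
Put $t_e=z_e^{1/\nu}$ and suppose that $D=pq$. The \emph{width} of a Laurent polynomial in $t_e$ is the difference between its extreme exponents in that variable. The two extreme coefficients of $D$ in $t_e$ are $-1/4$ times the principal minor complementary to $e$.

Fix an index $j$, and specialize the $t_e$ with $j\notin e$ so that $g_e=0$. For $e\ni j$, the extreme coefficients of $D$ in $t_e$ become $-1/4$. So the widths of $p$ and $q$ in these variables do not change. The polynomial $D$ itself becomes
\[
D^0=1-\sum_{e\ni j}g_e^2=\text{const}-\tfrac14\sum_{e\ni j}\big(t_e^{2\nu}+t_e^{-2\nu}\big).
\]

The Newton polytope of $D^0$ is a cross-polytope of dimension $s-1\geq3$. Its $2$-faces are triangles, so its only Minkowski summands are points and homothetic copies of itself \cite[\S15.1]{Gr}. A non-trivial factorization of $D^0$ would therefore induce one of its top-degree part $\sum t_e^{2\nu}$. But a Fermat polynomial in at least three variables is irreducible. Hence $D^0$ is irreducible.

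It follows that one of $p,q$ has width zero in all the $t_e$ with $e\ni j$. It is the same factor for any two indices $j,l$, because $D$ has positive width in $t_{jl}$. That factor is a monomial.
\end{proof}

\begin{lem}\label{L:subst}
Let $e\mapsto e'$ be a permutation of the pairs. Suppose that the substitution $z_{e'}\mapsto c_ez_e^{q_e}$, with $c_e\in k^*$ and $q_e\in\Q^*$, multiplies $D$ by a unit of $R$. Then $q_e=\pm1$ and $c_e=\pm1$ for all $e$. If $s=4$, the permutation is induced by a permutation of the four indices.
\end{lem}

\begin{proof}
The extreme exponents of $z_e$ are $\pm2$ in $D$, and $\pm2q_e$ after the substitution. So $q_e=\pm1$ and the unit is a constant.

The polynomial $D$ is invariant under each inversion $z_e\mapsto z_e^{-1}$. It contains a monomial with exponent $1$ in $z_e$, since the coefficient of $g_e$ in the determinant is not zero. This monomial and its image under the inversion have equal coefficients in $D$. After the substitution, their coefficients have ratio $c_e^{\pm2}$. Hence $c_e^2=1$.

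For $s=4$, the monomials of $D$ which involve exactly three variables correspond to the four triangles. So the permutation preserves triangles. Associating with each triangle the opposite index gives the required permutation of the indices.
\end{proof}

\subsection{Independence properties}
Now let $P$ be a polytope whose Gram matrix $G$ is $k$-generic. Choose a point of $\Sigma^f$ over $G$ which is generic over $k$. This identifies $L=k(\Sigma^f)$ with a subfield of $\C$ containing $k(G)$.

\begin{lem}\label{L:divisor}
Let $|I|=s$ with $2\leq s<r$. There is a prime divisor $Z_I\subset\Sigma^f$ such that:
\begin{enumerate}
\item $D_I$ vanishes to order one along $Z_I$;
\item no other $D_J$ with $|J|\leq s$ vanishes on $Z_I$;
\item the map $(g_e)_{e\subset I}$ sends $Z_I$ dominantly to a hypersurface.
\end{enumerate}
\end{lem}

\begin{proof}
Say $I=\{1,\dots,s\}$, and let $(b_j)$ be an orthonormal basis of $\C^r$. Take $n_j=b_j$ for $j<s$ and
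\[
n_s=\frac{b_1+\dots+b_{s-1}}{\sqrt{s-1}}+b_s+i\,b_{s+1}.
\]
These unit vectors are independent, so $(g_e)_{e\subset I}$ is a submersion there. At this point $D_I=0$ and $\partial D_I/\partial g_{1s}\neq0$, while $D_J\neq0$ for all $J\subsetneq I$.

Suppose $J\not\subset I$ and $|J|\leq s$. Then $J\cap I\neq I$, and $D_J\neq0$ when the vectors indexed by $J\setminus I$ are orthonormal and orthogonal to those indexed by $J\cap I$. So all these $D_J$ are non-zero for a general choice of $n_{s+1},\dots,n_f$. Let $Z_I$ be the component of $\{D_I=0\}$ through the resulting point.
\end{proof}

Let $W_P\subset M$ be the span of the $z_e$, where $e$ runs over the ridges. Let $K_P$ be the field generated over $k$ by all their rational powers. It depends only on $W_P$.

\begin{lem}\label{L:first}
If $r\geq3$, the $z_e$ are linearly independent in $M$. If $P$ is simple and $d\geq4$, then $K_P$ has transcendence degree $\dim Y_{f,r}$ over $k$.
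\end{lem}

\begin{proof}
By Lemma \ref{L:divisor} with $s=2$, the $D_e$ represent distinct non-trivial square classes of $L$. The number $z_e=-g_e+i\sqrt{D_e}$ has norm $1$ in $L(\sqrt{D_e})$ and is not in $k$. This proves the first claim.

For the second, put $n_j=(\tau p_j,\sqrt{1-\tau^2|p_j|^2})$ with $p_j\in\R^{r-1}$. Then
\[
g_{jl}=1-\tfrac12\tau^2|p_j-p_l|^2+O(\tau^4).
\]
The graph $\Gamma$ is rigid in $\R^{r-1}$. So for generic $p_j$ and small $\tau\neq0$, the map $(g_e)_{e\in\Gamma}$ has rank $f(r-1)-\binom r2$.
\end{proof}

For a face $I$ of codimension $4$, all six pairs $e\subset I$ are ridges. Let $V_I\subset W_P$ be the span of the corresponding $z_e$. Let $R_I\subset K_P$ be the $k$-algebra generated by their rational powers. These six $z_e$ are algebraically independent over $k$, so $R_I$ is a copy of the ring $R$ for $s=4$.

\begin{lem}\label{L:second}
Assume $r\geq5$, and let $I$ run over the faces of codimension $4$.
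\begin{enumerate}
\item There is a valuation $v_I:K_P^*\to\mathbf Z$ with $v_I(D_I)=1$ and $v_I(D_J)=0$ for the other faces $J$ of codimension $4$. It is non-negative on $R_I$, and an element of $R_I$ with positive valuation is divisible by $D_I$.
\item The $D_I$ represent distinct non-trivial square classes of $K_P$, and $z_{I|e}\in M_{D_I}$.
\item The $z_{I|e}$, for all flags $e\subset I$, are linearly independent in $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The extension $LK_P/L$ is generated by roots of the polynomials $t^{2\nu}+2g_et^\nu+1$. Their discriminants vanish only where $D_e=0$. So the order of vanishing along $Z_I$ is unramified in this extension, and extends to a $\mathbf Z$-valued valuation for which the $z_e^q$ are units. Let $v_I$ be its restriction to $K_P$.

The centre of $v_I$ in $R_\nu\subset R_I$ is a prime ideal containing $D_I$. It has height one by Lemma \ref{L:divisor}(3). So it equals $(D_I)$ by Lemma \ref{L:irred}.

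(2) This follows from (1) and \eqref{E:norm}.

(3) By (2) we may fix $I$. The link of $F_I$ is a spherical tetrahedron with dihedral angles $\theta_e$ and edge lengths $\theta_{I|e}$, where $e\subset I$. The cosines of its angles are algebraic over the cosines of its edge lengths. So the six $z_{I|e}$ are algebraically independent over $k$.
\end{proof}

\section{Recovering a polytope from its Dehn invariants}\label{S:main}

In this section $r\geq5$. Objects attached to the second polytope $Q$ carry a prime.

\subsection{Recovering the angles}
In view of Section \ref{S:volume}, we allow more general weights than volumes. Let $E$ be a $\Q$-vector space, and attach a weight $w_{F'}\in E$ to each face of codimension $4$. Put
\[
\mathcal D_w(P)=\sum_{F\supset F'}z_F\otimes z_{F'|F}\otimes w_{F'}\in M\otimes M\otimes E .
\]

\begin{prop}\label{P:angles}
Let $P$ be a simple polytope with $f$ facets, a $k$-generic Gram matrix and non-zero weights. Let $Q$ have at most $f$ facets, and assume that its weights are non-zero if its Gram matrix is $k$-generic. Suppose that $\mathcal D_w(P)=\mathcal D_{w'}(Q)$.

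Then $Q$ has $f$ facets and a $k$-generic Gram matrix. Its facets can be numbered so that $P$ and $Q$ have the same ridges and
\[
\theta'_e\in\{\theta_e,\ \pi-\theta_e\}\quad\text{for every ridge }e.
\]
\end{prop}

\begin{proof}
Define the \emph{support} of a tensor $T$ as the smallest subspace $V\subset M$ with $T\in V\otimes M\otimes E$.

\emph{Step 1: genericity of $Q$.} By Lemma \ref{L:second}(3), the support of $\mathcal D_w(P)$ is $W_P$. The support of $\mathcal D_{w'}(Q)$ lies in the span $W_Q$ of the $z'_F$. So $W_P\subset W_Q$, and $K_P$ is algebraic over $k(G')$. By Lemma \ref{L:first}, $k(G')$ has transcendence degree at least $\dim Y_{f,r}$. Hence $Q$ has exactly $f$ facets and $G'$ is $k$-generic.

Lemma \ref{L:second} and the first part of Lemma \ref{L:first} now apply to $Q$. In particular $W_P=W_Q$, and so $K_P=K_Q=:K$.

\emph{Step 2: faces of codimension $4$.} We have $\mathcal D_w(P)=\sum_IT_I$, where
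\[
T_I=\sum_{e\subset I}z_e\otimes z_{I|e}\otimes w_I\in M\otimes M_{D_I}\otimes E
\]
has support $V_I$. The same holds for $Q$, over the same field $K$. The spaces $M_\delta$ are in direct sum. So there is a bijection $I\mapsto I'$ between the faces of codimension $4$ of $P$ and of $Q$ such that
\begin{equation}\label{E:match}
D'_{I'}/D_I\in K^{*2}\qquad\text{and}\qquad V'_{I'}=V_I .
\end{equation}

\emph{Step 3: ridges.} A ridge $F_e$ has dimension at least $2$, so none of its facets contains all of its own ridges. Thus the sets $I\supset e$ have intersection $e$, and
\[
\Q z_e=\bigcap_{I\supset e}V_I=\bigcap_{I\supset e}V'_{I'} .
\]
The right-hand side is spanned by part of the basis $(z'_F)$ of $W_Q$. This gives a bijection $e\mapsto e'$ between ridges, with $z'_{e'}=c_ez_e^{q_e}$ for some $c_e\in k^*$ and $q_e\in\Q^*$. It sends the six pairs in $I$ to the six pairs in $I'$.

By \eqref{E:match}, $R'_{I'}=R_I$ and $v_I(D'_{I'})$ is odd. So $D_I$ divides $D'_{I'}$, by Lemma \ref{L:second}(1). By symmetry, they differ by a unit. Lemma \ref{L:subst} gives $z'_{e'}=\pm z_e^{\pm1}$, that is, $\theta'_{e'}\in\{\theta_e,\pi-\theta_e\}$. It also gives a bijection $\varphi_I:I\to I'$ inducing $e\mapsto e'$.

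\emph{Step 4: facets.} If $I$ and $J$ have three indices in common, then $\varphi_I$ and $\varphi_J$ agree on them, since each of these indices is the intersection of two common pairs. Now fix a facet $j$. Any two of its $(d-4)$-faces are joined by a chain of its $(d-4)$-faces in which consecutive terms lie in a common $(d-3)$-face of $F_j$. So $\varphi(j)=\varphi_I(j)$ does not depend on $I\ni j$. The map $\varphi$ induces $e\mapsto e'$, and exchanging $P$ and $Q$ provides its inverse.
\end{proof}

\subsection{Recovering the Gram matrix}
\begin{prop}\label{P:gram}
Let $P$ and $Q$ have $k$-generic Gram matrices, the same ridges and the same dihedral angles. Assume that $P$ is simple. Then $G=G'$.
\end{prop}

\begin{proof}
Suppose first that $\Gamma$ is globally rigid in $\R^{r-1}$. Realize $G$ by a generic point $(n_j)$ of $\Sigma^f$, and $G'$ by any point $(n'_j)$. For generic $b\in\C^r$ and $\lambda_j\in\C$, the points $b$ and $b+\lambda_jn_j$ form a generic placement of the cone over $\Gamma$. The points $0$ and $\lambda_jn'_j$ have the same squared edge lengths. By (F3) and (F5), all squared distances agree, so $G=G'$.

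This settles the Euclidean case. By (F2), it also settles the curved case when $\Gamma$ is $(d+1)$-connected. There is nothing to prove when $\Gamma$ is complete.

In the curved case, the real normals of $P$ span the cone over a simplicial $d$-polytope $P^*$ with graph $\Gamma$, and likewise for $Q$. We prove, by induction on $f$, that any two such real configurations with generic Gram matrices and the same products along $\Gamma$ are isometric.

In the cases not yet treated, $\Gamma$ is disconnected by a set $S$ of exactly $d$ vertices, since it is $d$-connected by Balinski's theorem. The $n_j$ with $j\in S$ span a non-degenerate hyperplane $H$ which contains no other normal. The vertices of a polytope in an open half-space induce a connected subgraph. So $\Gamma-S$ has exactly two components $S_+$ and $S_-$, lying on opposite sides of $H$. The same is true for the $n'_j$.

No edge of $P^*$ crosses $H$. Since the proper faces of $P^*$ are simplices, none of them crosses $H$ either. So the section of $P^*$ by $H$ is the simplex on $S$, and its edges are edges of $P^*$. The two halves of $P^*$ are therefore simplicial polytopes, whose graphs are induced by $\Gamma$ on $S\cup S_\pm$. The same holds for $Q^*$.

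By induction, there are real linear isometries $\gamma_\pm$ with $\gamma_\pm n_j=n'_j$ for $j\in S\cup S_\pm$. The isometry $\gamma_-^{-1}\gamma_+$ fixes $H$ pointwise and preserves each of its sides. So it is the identity.
\end{proof}

\subsection{Proof of Theorem \ref{T:polytope}}
Let $Q$ be scissors congruent to $P$, with at most $f$ facets. Since $\mathcal D_2(P)=\mathcal D_2(Q)$, Proposition \ref{P:angles} applies with volumes as weights. Put $\varepsilon_e=1$ if $\theta'_e=\theta_e$, and $\varepsilon_e=-1$ otherwise. The equality $\mathcal D_1(P)=\mathcal D_1(Q)$ reads
\[
\sum_ez_e\otimes\big(\vol F_e-\varepsilon_e\vol F'_e\big)=0 .
\]
The $z_e$ are independent and volumes are positive. Hence $\varepsilon_e=1$ and $\vol F_e=\vol F'_e$ for all $e$. Proposition \ref{P:gram} now gives $G=G'$.

In $\mathbf S^d$ and $\mathbf H^d$, this means that $P$ and $Q$ are congruent.

In $\mathbf E^d$, we may assume after an orthogonal transformation that $P$ and $Q$ have the same normals. They also have the same ridges, with the same volumes, so their area measures of order $d-2$ coincide. By the Aleksandrov--Fenchel--Jessen theorem \cite[\S8.1]{Sc}, two $d$-dimensional convex bodies with the same area measure of some order between $1$ and $d-1$ are translates of each other. \qed

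\section{The Euclidean four-simplex}\label{S:E4}

The only case of Theorem \ref{T:simplex} not covered so far is $X=\mathbf E^4$. There $\mathcal D_2$ vanishes identically, because the angles of a flat polygon add up to a multiple of $\pi$. We use instead the relation $\det G=0$ between the ten dihedral angles. Let $R$ and $D$ be as in Section \ref{S:angles}, with $s=5$.

\subsection{The Newton polytope}
\begin{lem}\label{L:newton}
The Newton polytope of $D$ is
\[
\Pi=\Big\{x\in\R^{10}:\ \sum_{e\ni j}|x_e|\leq2\ \text{ for }j=1,\dots,5\Big\}.
\]
Each linear automorphism of $\Pi$ is a signed permutation of the coordinates, whose underlying permutation comes from $\mathfrak S_5$.
\end{lem}

\begin{proof}
A term $\prod g_e^{m_e}$ of the determinant gives exponents in the box $\prod[-m_e,m_e]$, which lies in $\Pi$.

Conversely, let $x$ be a vertex of $\Pi$. Then $(|x_e|/2)_e$ is a vertex of the fractional matching polytope of the complete graph. So $|x_e|$ equals $2$ on some edges and $1$ on some odd cycles, all vertex-disjoint, and $0$ elsewhere \cite[Ch.~30]{Sch}. Hence $\prod g_e^{|x_e|}$ occurs in the determinant, with coefficient plus or minus a power of $2$. A box inside $\Pi$ can contain the vertex $x$ only as a corner, so no other term contributes to the exponent $x$. This proves the first claim.

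The facet normals of $\Pi$ form five cubes $C_j$. The cube $C_j$ consists of the $16$ vectors with entries $\pm1$ on the pairs $e\ni j$ and $0$ elsewhere. The transpose of an automorphism of $\Pi$ permutes these $80$ vectors $v$. It is orthogonal, because $\sum_v\langle v,x\rangle^2=32|x|^2$.

Two of these vectors have an even scalar product if and only if they lie in the same cube. So the cubes are permuted. Hence so are the pairwise intersections of their spans, which are the coordinate axes.
\end{proof}

\begin{rem}
For $s=4$, scalar products no longer distinguish the four cubes. Their $32$ vectors are then, up to scale, the half-spin weights of $D_6$. This is how the group of \cite{DL} appears from the present point of view.
\end{rem}

\subsection{End of the proof of Theorem \ref{T:simplex}}
Let $P\subset\mathbf E^4$ be a generic simplex, and $Q$ a simplex with $\mathcal D_1(Q)=\mathcal D_1(P)$.

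The matrix $G$ has transcendence degree $9$ and is algebraic over the ratios of the edge lengths. So after rescaling both simplices, we may assume that the ten squared edge lengths of $P$ are algebraically independent. By Heron's formula, the squared areas of the ten triangles are pairwise non-proportional irreducible polynomials in them. Hence the areas are linearly independent over $\Q$.

It follows that $W_P\subset W_Q$. Since $\dim W_P=10$ by Lemma \ref{L:first}, the two spaces are equal. So
\[
z'_e=c_e\prod_hz_h^{a_{eh}},\qquad c_e\in k^*,\quad A=(a_{eh})\in\mathrm{GL}_{10}(\Q).
\]
This substitution defines an automorphism of $R$, which turns evaluation at the angles of $Q$ into evaluation at the angles of $P$. Both evaluations kill $D$ and have an image of transcendence degree $9$. By Lemma \ref{L:irred}, both have kernel $(D)$. So the substitution multiplies $D$ by a unit.

The linear map induced on exponents thus sends $\Pi$ to a translate of itself, hence to itself by central symmetry. By Lemmas \ref{L:newton} and \ref{L:subst}, after renumbering we have $\theta'_e\in\{\theta_e,\pi-\theta_e\}$ for all $e$. As before, the equality of the invariants $\mathcal D_1$ forces $\theta'_e=\theta_e$ and $\vol F'_e=\vol F_e$. The simplices are therefore similar, with ratio $1$. \qed

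\section{Functional equations of the volume}\label{S:volume}

In this section $X$ is $\mathbf S^d$ or $\mathbf H^d$, of curvature $\kappa=\pm1$, and $n=\lceil d/2\rceil$.

\subsection{The symbol of a polytope}
Define $\mathcal S(F)$ by induction on the dimension. It is $1$ for a point. For a segment of length $\ell$, it is $\exp(i\ell)$ in the spherical case and $\exp(\ell)$ in the hyperbolic case. If $\dim F\geq2$, put
\[
\mathcal S(F)=\sum_{F'}z_{F'|F}\otimes\mathcal S(F'),
\]
where $F'$ runs over the ridges of $F$. Thus $\mathcal S(P)\in M^{\otimes n}$ is the tensor $\mathcal D_w(P)$ for the weights $w_{F'}=\mathcal S(F')$.

\begin{lem}\label{L:nonzero}
If $P$ has a $k$-generic Gram matrix, then $\mathcal S(F)\neq0$ for every face $F$.
\end{lem}

\begin{proof}
The normals of a face $F_I$ of positive dimension are obtained by projecting some of the $n_j$ orthogonally to those indexed by $I$, and normalizing. Every configuration of unit vectors arises in this way, so $F_I$ has a $k$-generic Gram matrix.

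For a segment, this means that $\cos\ell$ or $\cosh\ell$ is not in $k$. In higher dimension, the $z_{F'|F}$ are independent by Lemma \ref{L:first}, and we conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{T:volume}}
The entries of $\mathcal S(P_x)$ and $\mathcal S(Q_x)$ are nowhere vanishing algebraic functions on $U$. Modulo constants, they generate a free abelian group $\Lambda$. Let $a_1,\dots,a_N$ represent a basis.

On a sufficiently general segment in $U$, the $a_j$ remain multiplicatively independent modulo constants. They extend to meromorphic functions on a compact Riemann surface, with linearly independent divisors. So no non-trivial linear combination of the forms $d\log a_j$ is exact. By Chen's theorem (\cite{Ch}; see also \cite{DDMS}), the iterated integrals of the words in these forms, taken from a fixed base point, are then linearly independent over $\C$ as functions on the segment.

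For every face $F$ of dimension at least $2$, Schl\"afli's formula \cite{Mi} states that
\begin{equation}\label{E:schlafli}
d\vol F=\frac{\kappa}{\dim F-1}\sum_{F'}\vol F'\;d\theta_{F'|F}.
\end{equation}
Following Aomoto \cite{Ao}, we iterate it. This expresses $\vol P_x$ as a linear combination of iterated integrals of length at most $n$. The part of length $n$ is given by $\mathcal S(P_x)$, up to a non-zero factor which depends only on $X$. The same holds for $Q_x$. Since the two volumes differ by a constant, the two symbols are equal in $\Lambda^{\otimes n}$.

Each entry of the symbols is a constant times a monomial in the $a_j$. Choose $k$ so that it contains these finitely many constants. Then $\mathcal S(P_x)=\mathcal S(Q_x)$ in $M^{\otimes n}$ for every $x\in U$.

Since the family $(P_x)$ is complete, its Gram matrix is $k$-generic for almost every $x$. For such $x$, Lemma \ref{L:nonzero} allows us to apply Proposition \ref{P:angles}. There are finitely many possible numberings and signs, so one choice is valid on a set of positive measure. By analyticity it is valid on all of $U$. For each ridge we thus have, identically, either $\theta'_e=\theta_e$ or $\theta'_e=\pi-\theta_e$. Define $\varepsilon_e=\pm1$ accordingly. Then \eqref{E:schlafli} gives
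\[
\sum_e\big(\vol F_e-\varepsilon_e\vol F'_e\big)\,d\theta_e=0 .
\]

On the segment, each coefficient is a linear combination of iterated integrals. The $d\theta_e$ are independent linear combinations of the $d\log a_j$, by Lemma \ref{L:first}. After one more integration, the independence of iterated integrals shows that every coefficient vanishes. So all the $\varepsilon_e$ equal $1$.

By Proposition \ref{P:gram}, $P_x$ and $Q_x$ have the same Gram matrix for almost every $x$, hence for every $x$. \qed

\section{Remaining questions}\label{S:questions}

The argument of Section \ref{S:E4} uses the fact that the angles of a Euclidean simplex satisfy a single equation. For polytopes with more facets, the Newton polytope would have to be replaced by a tropical variety.

\begin{question}
Does Theorem \ref{T:polytope} hold in $\mathbf E^4$?
\end{question}

Theorem \ref{T:volume} concerns complete families. On smaller families the Regge symmetry survives: one can apply it to the first factor of the orthogonal join of a spherical tetrahedron with any spherical simplex.

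\begin{question}
For $d\geq4$, what is the largest dimension of a family of spherical or hyperbolic $d$-simplices which carries a non-trivial volume-preserving algebraic transformation?
\end{question}

\end{document}
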